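\documentclass[a4paper, 11pt, oneside]{amsart}

\usepackage[top=25mm,bottom=25mm,left=20mm,right=20mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ud}{{\: \rm d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{The optimal time constant \\ in the Li--Yau inequality on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every Carnot group of step two the Li--Yau inequality holds with the optimal time constant,
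which is one half of the homogeneous dimension. In each higher step we construct groups on which it fails
with this constant.
\end{abstract}

\maketitle

\section{Introduction}
Differential Harnack inequalities are among the basic tools in the study of heat semigroups, and their
constants carry geometric information. The aim of this paper is to decide whether, on a \emph{Carnot group},
the constant which plays the role of the dimension can be taken equal to the \emph{homogeneous dimension}.

The subject begins with Li and Yau \cite{LY}. They proved that on a complete $n$-dimensional Riemannian manifold with
non-negative Ricci curvature, every positive solution of $\partial_t u = \Delta u$ satisfies
\[
	|\nabla \log u|^2 - \partial_t \log u \leq \frac{n}{2t}.
\]
Integration along geodesics gives, for $s < t$,
\[
	u(s, x) \leq u(t, y) \Big(\frac{t}{s}\Big)^{n/2} \exp\bigg(\frac{\dist(x,y)^2}{4(t-s)}\bigg).
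\]
The exponent $n/2$ is exact for the Gauss--Weierstrass kernel.

Let $G$ be a Carnot group with sub-Laplacian $L$, horizontal gradient $\nabla_H$ and homogeneous dimension $Q$.
By a Li--Yau inequality on $G$ we mean an estimate
\begin{equation}
	\label{eq:LY}
	A |\nabla_H \log u|^2 - \partial_t \log u \leq \frac{C}{t},
\end{equation}
with some $A > 0$, valid for all positive solutions of $\partial_t u = L u$. We call $C$ its \emph{time constant}.
At the identity the heat kernel is a multiple of $t^{-Q/2}$, so necessarily $C \geq Q/2$.

Gradient estimates for sums of squares of vector fields go back to Cao and Yau \cite{CY}. The scale invariant
inequality \eqref{eq:LY} was obtained on the three-dimensional Heisenberg group by Bakry, Baudoin, Bonnefont and
Qian \cite{BBBQ}, and on all Carnot groups of step two by Baudoin and Garofalo \cite{BG}, as a consequence of their generalized
curvature-dimension inequality. For related work we refer to \cite{BBG}, \cite{GT} and \cite{Qian}, and for
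precise bounds on the heat kernels of groups of Heisenberg type to \cite{Li} and \cite{El}.

The curvature-dimension method does not reach the value $Q/2$. If the two layers of $G$ have dimensions $n$ and $m$,
then $Q = n + 2m$, whereas \cite{BG} gives $C = D/2$ with $D \geq n + 6m$. On the three-dimensional Heisenberg group
$D = 8$ and $Q = 4$. This leaves the following problem, which to the best of our knowledge has remained open.
\begin{quote}
	\em
	Is the gap between $D$ and $Q$ only a loss in the method? That is, does \eqref{eq:LY} hold
	on every Carnot group with $C = Q/2$?
\end{quote}
The answer depends on the step. On every group of step two we prove that
\begin{equation}
	\label{eq:intro}
	A \big(|\nabla_H \log u|^2 + 2t |\nabla_V \log u|^2\big) - \partial_t \log u \leq \frac{Q}{2t},
\end{equation}
where $\nabla_V$ is the vertical gradient and $A > 0$ depends only on $n$ and $m$ (see Theorem \ref{thm:LY}).
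This gives the parabolic Harnack inequality with the exact factor $(t/s)^{Q/2}$ (see Corollary \ref{cor:Harnack}).
On the other hand, in every step $r \geq 3$ there is a group on which \eqref{eq:LY} with $C = Q/2$ is false even
for $A = 0$ (see Theorem \ref{thm:three}).

The function $t \mapsto t^{Q/2} p_t(g)$, where $p_t$ is the heat kernel, is non-decreasing for all $g$ exactly when $p_t$ is
\emph{unimodal} along the orbits of dilations. The main step towards \eqref{eq:intro} is a quantitative form of this
unimodality (see Theorem \ref{thm:mono}). In L\'evy's Fourier series \cite{Levy} the stochastic area is bilinear in two
independent Gaussian families. Conditioning on the first family controls a scaling of all $n+m$ coordinates, and
conditioning on the second controls a scaling of the $m$ vertical ones. The dilations are the compositions of these two
scalings. Conditional Gaussianity of the area is a familiar device; it was used for simulation in \cite{Wik}, for heat kernel
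formulas in \cite{DEM}, and for couplings in \cite{ABBF}. The gradient term in \eqref{eq:intro} is estimated by the same
representation near the identity, and by the inequality of \cite{BG} away from it.

In step three we use many coordinates of degree two to confine the horizontal path, in the spirit of \cite{DV}.
As their number grows, the law of a fixed block of the remaining coordinates converges to an explicit Gaussian
mixture. Unimodality would pass to the limit, and the limit does not have it.

In Subsection \ref{sec:examples} we show that $t^{Q/2} p_t$ is also non-decreasing for every left-invariant
Riemannian metric on a two-step nilpotent group, and on the unipotent triangular groups, whose step is arbitrary.
We do not find the best value of $A$ in \eqref{eq:intro}. Our groups of step three have large dimension, and we do not
decide the case of the Engel group.

\section{Preliminaries}
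Let $G$ be a Carnot group, i.e. a simply connected Lie group whose Lie algebra has a stratification
$V_1 \oplus \dots \oplus V_r$. The number $r$ is its step, and $Q = \sum_j j \dim V_j$. We write $\delta_\lambda$ for the
dilations and $e$ for the identity. For a basis $X_1, \ldots, X_n$ of $V_1$, regarded as left-invariant vector fields, we set
$L = \sum_i X_i^2$ and $\nabla_H = (X_1, \ldots, X_n)$. The corresponding Carnot--Carath\'eodory distance is denoted by $\dist$.

The kernel $p_t$ of $e^{tL}$ is a positive Schwartz function (see \cite{FS}, \cite{VSC}). The function $p = p_{1/2}$
is the density at time one of the diffusion generated by $L/2$ and started at $e$. Moreover,
\begin{equation}
	\label{eq:scaling}
	p_t(g) = (2t)^{-Q/2} p\big(\delta_{1/\sqrt{2t}}\, g\big).
\end{equation}
Our central object is the function
\[
	\calE(g) = -\frac{\rm d}{{\rm d}\lambda}\bigg|_{\lambda = 1} \log p(\delta_\lambda g).
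\]
Differentiating \eqref{eq:scaling} we get
\begin{equation}
	\label{eq:time}
	\partial_t \log p_t(g) + \frac{Q}{2t} = \frac{1}{2t} \calE\big(\delta_{1/\sqrt{2t}}\, g\big).
\end{equation}
We also recall the Widder theorem for Carnot groups (see \cite{BU}): every positive solution of $\partial_t u = Lu$ on
$(0, T) \times G$ has the form
\begin{equation}
	\label{eq:Widder}
	u(t, g) = \int_G p_t(h^{-1} g) \, \mu({\rm d} h)
\end{equation}
for a non-negative Radon measure $\mu$.

\subsection{Groups of step two}
A Carnot group of step two is $\RR^n \times \RR^m$ with the product
\[
	(x, z)(x', z') = \big(x + x', z + z' + \tfrac12 [x, x']\big),
\]
where $[\cdot,\cdot] : \RR^n \times \RR^n \to \RR^m$ is bilinear, skew-symmetric, and its values span $\RR^m$. Here
\[
	X_i = \partial_{x_i} + \tfrac12 [x, e_i] \cdot \nabla_z, \qquad \delta_\lambda(x, z) = (\lambda x, \lambda^2 z),
\]
and we put $\nabla_V = \nabla_z$. For $\lambda \in \RR^m$ we define the matrix $J_\lambda$ by
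$J_\lambda x \cdot x' = \lambda \cdot [x, x']$. After a linear change of the variable $z$ we may, and do, assume that
\begin{equation}
	\label{eq:norm}
	\|J_\lambda\|_{\rm HS}^2 = \sum_{i,j} \big(\lambda \cdot [e_i, e_j]\big)^2 = |\lambda|^2, \qquad \lambda \in \RR^m.
\end{equation}
In particular, $\sum_j |[x, e_j]|^2 \leq m |x|^2$.

By \cite[Section 2]{BG}, the operator $L$ satisfies the inequality ${\rm CD}(0, \rho_2, \kappa, n)$ whenever
\[
	4 \rho_2 \leq \inf_{|\lambda| = 1} \|J_\lambda\|_{\rm HS}^2, \qquad \kappa \geq \sup_{|x| = 1} \sum_j |[x, e_j]|^2.
\]
Set $D = n\big(1 + \frac{3\kappa}{2\rho_2}\big)$.\footnote{Taking traces gives $n \kappa \geq 4 m \rho_2$, for any scalar
product on $\RR^m$. Hence $D \geq n + 6m$.}
Then \cite[Theorem 6.1]{BG} states that for $u = e^{tL} f$, with $0 \leq f \in C_c^\infty(G)$ and $f \not\equiv 0$,
\begin{equation}
	\label{eq:BG}
	|\nabla_H \log u|^2 + \frac{2\rho_2}{3} t |\nabla_V \log u|^2 \leq \frac{D}{n} \partial_t \log u + \frac{D^2}{2nt}.
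\end{equation}
By \eqref{eq:norm} we may take $\rho_2 = 1/4$ and $\kappa = m$. Let $f$ run through an approximate identity, set $t = 1/2$
and use \eqref{eq:time}. With $\vartheta = 1 + 6m$ we obtain
\begin{equation}
	\label{eq:BGp}
	|\nabla_H \log p|^2 + \tfrac{1}{12} |\nabla_V \log p|^2 \leq \vartheta (\calE - Q) + n \vartheta^2.
\end{equation}

\subsection{Gaussian mixtures}
For a positive definite matrix $C$, let $\varphi_C$ be the centered Gaussian density with covariance $C$.
\begin{lemma}
	\label{lem:mix}
	Let $\xi$ be a random vector in $\RR^N$ with a positive smooth density $p$. Suppose that, conditionally on some
	$\sigma$-field, $\xi$ is centered Gaussian with an almost surely invertible covariance $C$. Set
	\[
		M = -\frac{\nabla^2 p(0)}{p(0)}, \qquad q(g) = -g \cdot \nabla \log p(g).
	\]
	Then $M$ is positive definite, $q \geq 0$, and almost surely
	\begin{equation}
		\label{eq:q}
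		q(\xi) = \EE\big[\xi \cdot C^{-1} \xi \,\big|\, \xi\big].
	\end{equation}
	Moreover, for all $g, v \in \RR^N$,
	\begin{equation}
		\label{eq:grad}
		\big(v \cdot \nabla \log p(g)\big)^2 \leq (v \cdot M v) \, e^{g \cdot M g/2} \, q(g).
	\end{equation}
\end{lemma}
\begin{proof}
	We have $p(g) = \EE \varphi_C(g)$ for almost all $g$. By Fatou's lemma, $\EE \varphi_C(0) \leq p(0)$. Since
	$\varphi_C(g) \leq \varphi_C(0)$, the function $g \mapsto \EE \varphi_C(g)$ is continuous, so the equality holds everywhere.
	In particular, $p$ is even. Letting $s$ decrease to zero in
	\[
		\frac{p(0) - p(sv)}{s^2} = \EE\bigg[\varphi_C(0) \frac{1 - e^{-s^2 v \cdot C^{-1} v/2}}{s^2}\bigg],
	\]
	by the monotone convergence theorem we get
	\begin{equation}
		\label{eq:M}
		p(0) M = \EE\big[C^{-1} \varphi_C(0)\big].
	\end{equation}
	Thus we may differentiate under the expectation, and $\nabla p(g) = -\EE[C^{-1} g \, \varphi_C(g)]$. It follows that
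	$q(g) p(g) = \EE[g \cdot C^{-1} g \, \varphi_C(g)] \geq 0$, which is \eqref{eq:q} by the Bayes formula.

	Next, by the Cauchy--Schwarz inequality and \eqref{eq:M},
	\[
		\big(v \cdot \nabla p(g)\big)^2
		\leq \EE\big[g \cdot C^{-1} g \, \varphi_C(g)\big] \, \EE\big[v \cdot C^{-1} v \, \varphi_C(0)\big]
		= q(g) p(g) \, p(0) \, (v \cdot M v).
	\]
	Finally, Jensen's inequality for the probability measure $p(0)^{-1} \varphi_C(0) \PP$, together with \eqref{eq:M}, gives
	$p(g) \geq p(0) e^{-g \cdot M g/2}$. This proves \eqref{eq:grad}.
\end{proof}

\section{Unimodality of the heat kernel}
In this section and the next one $G$ has step two. Let $B$ be a standard Brownian motion in $\RR^n$. Then $p$ is the density of
\[
	\xi = (x, z) = \bigg(B_1, \frac12 \int_0^1 [B_s, {\rm d} B_s]\bigg).
\]
Set $\gamma_k = (2\pi k)^{-1}$, so that $\sum_{k \geq 1} \gamma_k^2 = 1/24$. We expand
\[
	B_s = s x + \sqrt2 \sum_{k \geq 1} \gamma_k \big(a_k (1 - \cos 2\pi k s) - b_k \sin 2 \pi k s\big),
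\]
where $x, a_1, b_1, a_2, b_2, \ldots$ are independent standard Gaussian vectors in $\RR^n$. Integration term by term gives
the classical formula (see \cite{Levy}, \cite{KPW})
\begin{equation}
	\label{eq:Levy}
	z = \sum_{k \geq 1} \gamma_k \big[a_k, b_k + \sqrt2 x\big],
\end{equation}
with convergence in $L^2$. We read it in two ways.

Given $a = (a_k)$, the whole vector $\xi$ is linear in $(x, b)$. Hence it is centered Gaussian, and its covariance $C$ satisfies
\begin{equation}
	\label{eq:C}
	(v, \lambda) \cdot C (v, \lambda) = \big|v + \sqrt2 J_\lambda \bar a\big|^2 + \sum_{k \geq 1} \gamma_k^2 |J_\lambda a_k|^2,
	\qquad \bar a = \sum_{k \geq 1} \gamma_k a_k.
\end{equation}
Given $(x, b)$, the vector $z$ is linear in $a$. Hence it is centered Gaussian, and its covariance $C'$ satisfies
\[
	\lambda \cdot C' \lambda = \sum_{k \geq 1} \gamma_k^2 \big|J_\lambda (b_k + \sqrt2 x)\big|^2.
\]
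Almost surely, both $(a_k)$ and $(b_k + \sqrt2 x)$ span $\RR^n$. So, by \eqref{eq:norm}, $C$ and $C'$ are invertible.
In particular, Lemma \ref{lem:mix} applies to $\xi$, and we keep its notation. We have
\begin{equation}
	\label{eq:split}
	\calE = q + q', \qquad \text{where} \quad q'(x, z) = -z \cdot \nabla_z \log p(x, z).
\end{equation}

\begin{theorem}
	\label{thm:mono}
	On every Carnot group of step two, $0 \leq q \leq \calE$. Moreover, for all $(x, z) \in G$,
	\begin{equation}
		\label{eq:coercive}
		|x|^2 \leq \calE(x, z), \qquad 8 |z|^2 \leq \calE(x, z) \big(n + \calE(x, z)\big).
	\end{equation}
\end{theorem}
\begin{proof}
	Since $p$ is positive and smooth, it suffices to check that the inequalities hold almost surely at the point $\xi$.

	Let $F \in C_c^\infty(G)$. Gaussian integration by parts, conditionally on $(x, b)$, gives
	\[
		\EE\big[F(\xi) \, z \cdot C'^{-1} z\big] = \EE\big[{\rm div}_z (z F)(\xi)\big]
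		= -\int_G F \, z \cdot \nabla_z p = \EE\big[F(\xi) q'(\xi)\big].
	\]
	Therefore
	\begin{equation}
		\label{eq:qprime}
		q'(\xi) = \EE\big[z \cdot C'^{-1} z \,\big|\, \xi\big] \geq 0,
	\end{equation}
	and the first assertion follows from \eqref{eq:split}.

	For every vector $w$ we have $(w \cdot \xi)^2 \leq (w \cdot C w)(\xi \cdot C^{-1} \xi)$. We apply this to unit vectors
	$w = (v, 0)$ and $w = (0, \lambda)$. By \eqref{eq:C} and \eqref{eq:norm},
	\begin{equation}
		\label{eq:xz}
		|x|^2 \leq \xi \cdot C^{-1} \xi, \qquad |z|^2 \leq S \, (\xi \cdot C^{-1} \xi),
	\end{equation}
	where
	\[
		S = 2 |\bar a|^2 + \sum_{k \geq 1} \gamma_k^2 |a_k|^2.
	\]
	In view of \eqref{eq:q}, the first inequality yields $|x|^2 \leq q(\xi)$.

	To estimate $S$ we use the other conditioning. Fix $(x, b)$, and regard $a$ as the isonormal Gaussian process on
	$\ell^2(\RR^n)$. Then $z_l = a(\tau_l)$, where $\tau_1, \ldots, \tau_m \in \ell^2(\RR^n)$ have the Gram matrix $C'$.
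	For $f \in \ell^2(\RR^n)$, conditionally on $z$ the variable $a(f)$ has variance at most $\|f\|^2$ and mean
	$\langle f, \tau \rangle$, where
	\[
		\tau = \sum_{l=1}^m (C'^{-1} z)_l \, \tau_l, \qquad \|\tau\|^2 = z \cdot C'^{-1} z.
	\]
	If $h = (h_k)$ is a unit vector in $\ell^2$, then $h \otimes e_1, \ldots, h \otimes e_n$ are orthonormal. Thus, by Bessel's inequality,
	\[
		\EE\Big[\Big|\sum_{k} h_k a_k\Big|^2 \,\Big|\, x, b, z\Big] \leq n + z \cdot C'^{-1} z.
	\]
	We apply this to each $a_k$ and to $\sqrt{24} \, \bar a$. By \eqref{eq:qprime},
	\[
		\EE[S \,|\, \xi] \leq \frac{3}{24} \big(n + q'(\xi)\big).
	\]
	Now \eqref{eq:xz}, the conditional Cauchy--Schwarz inequality and \eqref{eq:q} give
	\[
		|z|^2 \leq \Big(\EE\Big[S^{1/2} (\xi \cdot C^{-1} \xi)^{1/2} \,\Big|\, \xi\Big]\Big)^2
		\leq \frac18 \big(n + q'(\xi)\big) q(\xi).
	\]
	Since $q, q' \leq \calE$, this proves \eqref{eq:coercive}.
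\end{proof}

\begin{corollary}
	On a Carnot group of step two, $\lambda \mapsto p_t(\delta_\lambda g)$ has a negative derivative on $(0, \infty)$ for every
	$g \neq e$. In particular, $e$ is the only critical point of $p_t$.
\end{corollary}

\section{The Li--Yau inequality in step two}
To use \eqref{eq:grad} we need a bound for the Hessian of $p$ at the identity.
\begin{lemma}
	\label{lem:M}
	There is $K_0$, depending only on $n$ and $m$, such that $\tr M \leq K_0$.
\end{lemma}
\begin{proof}
	At $x = 0$ we have $L = \Delta_x$. Since $\calE(e) = 0$, the heat equation and \eqref{eq:time} give
	\begin{equation}
		\label{eq:trace}
		-\Delta_x p(e) = Q \, p(e).
	\end{equation}
	By \eqref{eq:Levy}, the Fourier transform of $z \mapsto p(0, z)$ is a positive multiple of
	\[
		\Phi(\lambda) = \prod_{k \geq 1} \EE \, e^{i \gamma_k J_\lambda a_k \cdot b_k}
		= \prod_{k \geq 1} \det\big(I + \gamma_k^2 J_\lambda^T J_\lambda\big)^{-1/2}.
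	\]
	The matrix $J_\lambda^T J_\lambda$ has trace $|\lambda|^2$, so its largest eigenvalue is at least $|\lambda|^2/n$. Hence
	\[
		e^{-|\lambda|^2/48} \leq \Phi(\lambda) \leq \prod_{k \geq 1} \big(1 + \gamma_k^2 |\lambda|^2/n\big)^{-1/2},
	\]
	and the right-hand side decays faster than any power of $|\lambda|$. Consequently,
	\[
		\tr M = Q + \frac{\int_{\RR^m} |\lambda|^2 \Phi(\lambda) \ud \lambda}{\int_{\RR^m} \Phi(\lambda) \ud \lambda}
	\]
	is bounded in terms of $n$ and $m$.
\end{proof}

\begin{proposition}
	\label{prop:kernel}
	There is $K > 0$, depending only on $n$ and $m$, such that
	\[
		|\nabla_H \log p|^2 + |\nabla_V \log p|^2 \leq K \calE.
	\]
\end{proposition}
\begin{proof}
	At the points where $\calE \geq 1$, by \eqref{eq:BGp} the left-hand side is at most $12(\vartheta + n \vartheta^2) \calE$.

	Suppose that $\calE(g) \leq 1$ for $g = (x, z)$. By \eqref{eq:coercive}, $|x| \leq 1$ and $|g|^2 \leq (n+9)/8$.
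	We apply \eqref{eq:grad} to the vectors $\big(e_i, \frac12 [x, e_i]\big)$, $1 \leq i \leq n$, and to the $m$ vertical coordinate
	vectors. The sum of their squared lengths is at most $n + 2m$. By Lemma \ref{lem:M} and the inequality $q \leq \calE$, we obtain
	\[
		|\nabla_H \log p(g)|^2 + |\nabla_V \log p(g)|^2 \leq Q K_0 \, e^{K_0 (n+9)/16} \, \calE(g). \qedhere
	\]
\end{proof}

We now pass from the kernel to arbitrary solutions by the usual convexity argument.
\begin{theorem}
	\label{thm:LY}
	Let $G$ be a Carnot group of step two with layers of dimensions $n$ and $m$. There is $A > 0$, depending only on $n$
	and $m$, such that every positive solution of $\partial_t u = L u$ on $(0, T) \times G$ satisfies
	\begin{equation}
		\label{eq:main}
		A \big(|\nabla_H \log u|^2 + 2t |\nabla_V \log u|^2\big) - \partial_t \log u \leq \frac{Q}{2t}.
	\end{equation}
	Moreover, $-\partial_t \log u(t, g) = Q/(2t)$ at some point $(t, g)$ if and only if $u$ is a multiple of the heat kernel with
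	pole at $g$. In particular, the constant $Q/2$ is optimal.
\end{theorem}
\begin{proof}
	Let $A = 1/K$. By \eqref{eq:scaling}, \eqref{eq:time} and Proposition \ref{prop:kernel},
	\begin{equation}
		\label{eq:convex}
		A \, \frac{|\nabla_H p_t|^2 + 2t |\nabla_V p_t|^2}{p_t} \leq \partial_t p_t + \frac{Q}{2t} p_t.
	\end{equation}
	The operators $\nabla_H$ and $\nabla_V$ commute with left translations, and the function $(w, s) \mapsto |w|^2/s$ is convex and
	homogeneous of degree one. Hence \eqref{eq:convex} remains true with $p_t$ replaced by the function \eqref{eq:Widder},
	provided that $\mu$ has compact support.

	For a general $\mu$, let $u_j$ correspond to the restrictions of $\mu$ to compact sets which exhaust $G$. Then $u_j$ increases to $u$,
	so it converges in $L^1_{\rm loc}$. Since $\partial_t - L$ is hypoelliptic, all derivatives converge locally uniformly.
	This proves \eqref{eq:main}. The same approximation and the monotone convergence theorem give
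	\[
		\partial_t u(t, g) + \frac{Q}{2t} u(t, g)
		= \frac{1}{2t} \int_G \calE\big(\delta_{1/\sqrt{2t}}(h^{-1} g)\big) \, p_t(h^{-1} g) \, \mu({\rm d} h).
	\]
	By Theorem \ref{thm:mono}, $\calE$ is positive off $e$, and $\calE(e) = 0$. So the integral vanishes exactly when $\mu$ is
	concentrated at $g$.
\end{proof}

\begin{corollary}
	\label{cor:Harnack}
	Under the assumptions of Theorem \ref{thm:LY}, for all $g, h \in G$ and $0 < s < t < T$,
	\[
		u(s, g) \leq u(t, h) \Big(\frac{t}{s}\Big)^{Q/2} \exp\bigg(\frac{\dist(g, h)^2}{4A(t-s)}\bigg).
	\]
	For $g = h$, equality holds for the heat kernel with pole at $g$.
\end{corollary}
\begin{proof}
	Let $\sigma: [s, t] \to G$ be a horizontal curve from $g$ to $h$ with constant speed $v = \dist(g, h)/(t-s)$. By \eqref{eq:main},
	\[
		\frac{\rm d}{{\rm d} \tau} \log u\big(\tau, \sigma(\tau)\big)
		\geq A |\nabla_H \log u|^2 - v |\nabla_H \log u| - \frac{Q}{2\tau}
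		\geq -\frac{v^2}{4A} - \frac{Q}{2\tau},
	\]
	and it remains to integrate.
\end{proof}

\begin{remark}
	The coefficient $A$ has to depend on the dimensions. By \eqref{eq:trace}, there is a unit vector $v \in \RR^n$ with
	$\beta = (v, 0) \cdot M (v, 0) \geq Q/n$. At the point $(s v, 0)$, as $s \to 0$, we have $\calE = \beta s^2 + o(s^2)$ and
	$|\nabla_H \log p|^2 \geq \beta^2 s^2 + o(s^2)$. Thus \eqref{eq:LY} with $C = Q/2$ forces $A \leq n/Q$.
\end{remark}

\section{Groups of higher step}
\subsection{Failure of the inequality}
Let $d = 9$. For $k \geq 1$, let $G_k$ be the space with coordinates
\[
	x \in \RR^d, \qquad (y_j, z_j) \in \RR^d \times \RR \quad (1 \leq j \leq k), \qquad
	\theta = (\eta, \zeta, w) \in \RR \times \RR^d \times \RR.
\]
In the product of an unprimed and a primed element the coordinates $x$, $y_j$ and $\eta$ are added, and the remaining ones are
\[
	z_j + z_j' + x \cdot y_j', \qquad \zeta + \zeta' + \eta' x, \qquad w + w' + 2 x \cdot \zeta' + |x|^2 \eta'.
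\]
This is the semidirect product of $\RR^d$ with a vector group. As a basis of $V_1$ we take the left-invariant fields
\[
	X_i = \partial_{x_i}, \qquad Y_{ji} = \partial_{y_{ji}} + x_i \partial_{z_j}, \qquad
	W = \partial_\eta + x \cdot \nabla_\zeta + |x|^2 \partial_w.
\]
With $T_i = \partial_{\zeta_i} + 2 x_i \partial_w$, the non-zero brackets are
\[
	[X_i, Y_{ji}] = \partial_{z_j}, \qquad [X_i, W] = T_i, \qquad [X_i, T_i] = 2 \partial_w.
\]
Hence $G_k$ is a Carnot group of step three with $Q = k(d+2) + 3d + 4$. The coordinates $x, y_j, \eta$ have degree one,
$z_j, \zeta$ have degree two, and $w$ has degree three. On the last block the dilations act by
\[
	\Delta_\lambda \theta = (\lambda \eta, \lambda^2 \zeta, \lambda^3 w), \qquad \det \Delta_\lambda = \lambda^{2d+4}.
\]

Let $B, \beta^1, \ldots, \beta^k$ be standard Brownian motions in $\RR^d$ and let $\beta$ be a real one, all independent.
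Put $P(x) = (1, x, |x|^2) \in \RR^{d+2}$. The function $p$ on $G_k$ is the density of the vector $\xi$ with the coordinates
\[
	x = B_1, \qquad y_j = \beta^j_1, \qquad z_j = \int_0^1 B_s \cdot {\rm d} \beta^j_s, \qquad
	\theta = \int_0^1 P(B_s) \ud \beta_s.
\]
Given $B$, the blocks $(y_j, z_j)$ and $\theta$ are independent and centered Gaussian. Writing $\bar B = \int_0^1 B_s \ud s$,
their covariances are, respectively,
\[
	H = \begin{pmatrix} I & \bar B \\ \bar B^T & \int_0^1 |B_s|^2 \ud s \end{pmatrix},
	\qquad
	\Gamma(B) = \int_0^1 P(B_s) P(B_s)^T \ud s.
\]
Observe that $\det H = V$, where $V = \int_0^1 |B_s - \bar B|^2 \ud s$.

For $\omega \in \RR^d$ we define
\[
	\Gamma_\omega = \int_{\RR^d} P(x) P(x)^T \varphi_I(x - \omega) \ud x.
\]
\begin{lemma}
	\label{lem:limit}
	For every $k$ we have $\EE V^{-k/2} < \infty$. Let $\PP_k$ be the probability measure proportional to $V^{-k/2} \PP$, and let
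	$\sigma_k = \sqrt{4k/d}$. As $k \to \infty$, the law of $\Gamma(\sigma_k B)$ under $\PP_k$ converges weakly to the law
	of $\Gamma_\omega$, where $\omega$ is centered Gaussian with covariance $2I$.
\end{lemma}
\begin{proof}
	With independent standard Gaussian vectors $N_l$ in $\RR^d$, we have
	\[
		B_s - \bar B = \sum_{l \geq 1} \frac{\sqrt2 \cos \pi l s}{\pi l} N_l, \qquad V = \sum_{l \geq 1} \frac{|N_l|^2}{\pi^2 l^2}.
	\]
	Therefore $\EE e^{-\kappa^2 V/2} = (\kappa/\sinh \kappa)^{d/2}$. Since $V^{-k/2}$ is a constant multiple of
	$\int_0^\infty \kappa^{k-1} e^{-\kappa^2 V/2} \ud \kappa$, the first assertion follows. We also see that $\PP_k$ is a mixture of the probability
	measures $\PP^\kappa$ proportional to $e^{-\kappa^2 V/2} \PP$, in which $\kappa$ has a density proportional to
	\[
		\kappa^{k-1} \Big(\frac{\kappa}{\sinh \kappa}\Big)^{d/2}.
	\]
	On $(0, 1)$ this function is at most one. On $[1, \infty)$ it is comparable with $\kappa^{k + d/2 - 1} e^{-d \kappa/2}$, uniformly in $k$.
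	Thus, by the law of large numbers for the gamma distribution, $\kappa/k \to 2/d$ in probability. In particular,
	$\kappa \to \infty$ and $\sigma_k/\sqrt{2\kappa} \to 1$. It remains to find the limit law of $\Gamma(\sqrt{2\kappa} B)$ under
	$\PP^\kappa$ as $\kappa \to \infty$.

	Under $\PP^\kappa$, the process $U_s = \sqrt{2\kappa}(B_s - \bar B)$ has independent centered Gaussian coordinates. Their
	covariance, for $s \leq t$, equals
	\[
		R(s, t) = 4\kappa \sum_{l \geq 1} \frac{\cos \pi l s \, \cos \pi l t}{\pi^2 l^2 + \kappa^2}
		= \frac{2 \cosh (\kappa s) \cosh (\kappa (1-t))}{\sinh \kappa} - \frac{2}{\kappa}.
	\]
	The function $R$ is bounded uniformly in $\kappa \geq 1$. As $\kappa \to \infty$, we have $R(0, 0) \to 2$,
	$R(s, s) \to 1$ for $0 < s < 1$, and $R(s, t) \to 0$ for $s \neq t$. For a polynomial $f$, the expectations of $f(U_s)$ and
	$f(U_s) f(U_t)$ are polynomials in the values of $R$. Hence, by the dominated convergence theorem,
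	\[
		\int_0^1 f(U_s) \ud s \longrightarrow \int_{\RR^d} f(x) \varphi_I(x) \ud x
	\]
	in $L^2$. Moreover, $-U_0$ converges in law to $\omega$. Because $\sqrt{2\kappa} B_s = U_s - U_0$, the entries of
	$\Gamma(\sqrt{2\kappa} B)$ are polynomials in $U_0$ and in finitely many such integrals. The claim follows from Slutsky's theorem.
\end{proof}

\begin{theorem}
	\label{thm:three}
	For every $r \geq 3$ and $N \geq 0$ there are a Carnot group of step $r$ and a point $(t, g)$ such that
	\[
		-\partial_t \log p_t(g) > \frac{Q + N}{2t}.
	\]
	For $r = 3$ one can take $G_k$ with any sufficiently large $k$.
\end{theorem}
\begin{proof}
	On a direct product of Carnot groups the heat kernels are multiplied and the homogeneous dimensions are added. Since
	$-\partial_t \log p_t(e) = Q/(2t)$ on every group, it suffices to consider $r = 3$.

	Suppose, on the contrary, that for infinitely many $k$ we have $\calE \geq -N$ on $G_k$; see \eqref{eq:time}. For these $k$, the function
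	$\lambda \mapsto \lambda^{-N} p(\delta_\lambda g)$ is non-increasing for each $g$. Therefore, for every Borel function $\Psi \geq 0$ on $G_k$,
	\begin{equation}
		\label{eq:test}
		\lambda^{-Q-N} \EE \Psi\big(\delta_\lambda^{-1} \xi\big) = \lambda^{-N} \int_{G_k} \Psi(g) p(\delta_\lambda g) \ud g
	\end{equation}
	is non-increasing in $\lambda$. Let $0 \leq F \in C_c(\RR^{d+2})$ and $\epsilon > 0$. We take
	\[
		\Psi = F(\theta) \prod_{j=1}^k \varphi_{\epsilon^2 I}(y_j, z_j).
	\]
	With $D_\lambda = \diag(\lambda I, \lambda^2)$, we have
	\[
		\EE\Big[\lambda^{-d-2} \varphi_{\epsilon^2 I}\big(y_j/\lambda, z_j/\lambda^2\big) \,\Big|\, B\Big]
		= (2\pi)^{-(d+1)/2} \det\big(H + \epsilon^2 D_\lambda^2\big)^{-1/2}.
	\]
	As $\epsilon$ decreases to zero, the last factor increases to $V^{-1/2}$. By conditional independence and the monotone convergence
	theorem, we deduce from \eqref{eq:test} that
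	\begin{equation}
		\label{eq:nu}
		\lambda \longmapsto \lambda^{-N-3d-4} \int F\big(\Delta_\lambda^{-1} \theta\big) \, \nu({\rm d} \theta)
		\quad \text{is non-increasing for all } 0 \leq F \in C_c(\RR^{d+2}),
	\end{equation}
	where $\nu$ is the law of $\theta$ under $\PP_k$. The exponent in \eqref{eq:nu} does not depend on $k$.

	The matrix $\diag(1, \sigma_k I, \sigma_k^2)$ commutes with $\Delta_\lambda$, so \eqref{eq:nu} also holds for the image of $\nu$
	under this matrix. The image is the mixture, under $\PP_k$, of the centered Gaussian laws with covariances $\Gamma(\sigma_k B)$.
	Property \eqref{eq:nu} is preserved by weak limits. Hence, by Lemma \ref{lem:limit}, it holds for the measure with the density
	\[
		f(\theta) = \EE \varphi_{\Gamma_\omega}(\theta).
	\]
	The polynomials $1$, $x_i - \omega_i$ and $(|x - \omega|^2 - d)/\sqrt{2d}$ are orthonormal with respect to
	$\varphi_I(x - \omega) \ud x$. They are obtained from $P$ by a triangular matrix whose determinant does not depend on $\omega$.
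	Thus, for some $c > 0$,
	\[
		f(\eta, \zeta, w) = c \, \EE \exp\bigg(-\frac{\eta^2 + |\zeta - \eta \omega|^2}{2}
		- \frac{\big(w - 2 \omega \cdot \zeta + (|\omega|^2 - d) \eta\big)^2}{4d}\bigg).
	\]
	In particular, $f$ is continuous. Now \eqref{eq:nu} means that $\lambda \mapsto \lambda^{-N-d} f(\Delta_\lambda \theta)$ is
	non-increasing for each $\theta$, and so
	\begin{equation}
		\label{eq:contra}
		f(\theta) \leq 2^{(N+d)/2} f\big(\Delta_{1/\sqrt2} \, \theta\big).
	\end{equation}

	We test this inequality at $\theta_\tau = (\tau, 0, d\tau)$. For $s > 0$,
	\[
		f\big(\Delta_{\sqrt s} \, \theta_\tau\big) = c \, \EE \, e^{-\tau^2 \psi(s, |\omega|^2)/2},
		\qquad
		\psi(s, \rho) = s \bigg(1 + \rho + \frac{(ds + \rho - d)^2}{2d}\bigg).
	\]
	Since $\partial_\rho \psi = s(ds + \rho)/d > 0$ and $d = 9$, for all $\rho \geq 0$ we have
	\[
		\psi(1/2, \rho) \geq \psi(1/2, 0) = \frac{17}{16}.
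	\]
	On the other hand, $\psi(1, 0) = 1$, so the event $\{\psi(1, |\omega|^2) \leq 33/32\}$ has a probability $c' > 0$. Consequently,
	\[
		f\big(\Delta_{1/\sqrt2} \, \theta_\tau\big) \leq c \, e^{-34 \tau^2/64}, \qquad f(\theta_\tau) \geq c \, c' e^{-33 \tau^2/64}.
	\]
	For large $\tau$ this contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Examples}
\label{sec:examples}
We close with two further families for which $t^{Q/2} p_t(g)$ is non-decreasing in $t$. The same is then true of $t^{Q/2} u(t, g)$
for every $u$ of the form \eqref{eq:Widder}.

\begin{example}
	Let $G$ be a simply connected two-step nilpotent Lie group with an arbitrary left-invariant Riemannian or sub-Riemannian metric,
	and let $Q$ be its degree of volume growth. Split the horizontal space orthogonally into its intersection with the commutator
	algebra and a complement. The Laplacian becomes $L + L_0$, where $L$ is the sub-Laplacian of a Carnot group of step two
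	with $Q = n + 2m$, and $L_0$ is a sum of squares of constant vertical fields.

	Let $(x, z)$ be as in \eqref{eq:Levy}, and let $Z$ be an independent centered Gaussian vector in $\RR^m$ whose covariance $R$ is
	the coefficient matrix of $L_0$. Denote by $f_{\sigma, \tau}$ the continuous density of
	\[
		\sqrt\sigma \, \big(x, \sqrt\tau \, z + Z\big).
	\]
	The heat kernel at time $t$ is $f_{2t, 2t}$. Given $a$, this vector is centered Gaussian, so
	$\sigma^{(n+m)/2} f_{\sigma, \tau}$ is non-decreasing in $\sigma$. Given $(x, b)$, its second component has covariance
	$\sigma(\tau C' + R)$, and
	\[
		\tau^{m/2} \varphi_{\sigma(\tau C' + R)}(w)
		= (2\pi\sigma)^{-m/2} \det(C' + R/\tau)^{-1/2} \, e^{-w \cdot (\tau C' + R)^{-1} w/(2\sigma)}.
	\]
	So $\tau^{m/2} f_{\sigma, \tau}$ is non-decreasing in $\tau$. Hence $t^{Q/2} f_{2t, 2t}$ is non-decreasing in $t$.
\end{example}

\begin{example}
	Let $G$ be the group of unipotent upper triangular matrices $(g_{ij})$ of size $r+1$, with $V_1$ spanned by the matrix units
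	$E_{l, l+1}$. It has step $r$. The function $p$ is the joint density of the iterated integrals
	\[
		\xi_{ij} = \int_{0 < s_i < \dots < s_{j-1} < 1} {\rm d} B^i_{s_i} \cdots {\rm d} B^{j-1}_{s_{j-1}}, \qquad i < j,
	\]
	of independent real Brownian motions $B^1, \ldots, B^r$. Fix $l$ and condition on all of them except $B^l$. The entries with
	$i \leq l < j$ are then Wiener integrals with respect to $B^l$, and the other entries are fixed.

	Write $\xi = (\xi', \xi'')$ accordingly, with $\xi' \in \RR^M$. If the conditional law of $\xi'$ has the Gaussian density $\varphi$
	on a subspace $E$, then for $F \geq 0$ the conditional expectation of $s^{-M} F(\xi'/s, \xi'')$ equals
	\[
		s^{\dim E - M} \int_E F(v, \xi'') \varphi(s v) \ud v,
	\]
	which is non-increasing in $s$. So $s \mapsto p(s g', g'')$ is non-increasing, that is,
	\[
		\sum_{i \leq l < j} g_{ij} \, \partial_{g_{ij}} p \leq 0.
	\]
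	The coordinate $g_{ij}$ has degree $j - i$. Summing over $l$ we get $\calE \geq 0$. Thus every step $r \geq 3$ contains both groups on
	which $t^{Q/2} p_t$ is non-decreasing and groups on which it is not.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABBF}
M.~Arnaudon, M.~B\'en\'efice, M.~Bonnefont, and D.~F\'eral, \emph{A coupling strategy for Brownian motions at fixed time on Carnot
groups using Legendre expansion}, preprint, 2024.

\bibitem{BBBQ}
D.~Bakry, F.~Baudoin, M.~Bonnefont, and B.~Qian, \emph{Subelliptic Li--Yau estimates on three dimensional model spaces},
Potential theory and stochastics in Albac, Theta, Bucharest, 2009, pp.~1--10.

\bibitem{BBG}
F.~Baudoin, M.~Bonnefont, and N.~Garofalo, \emph{A sub-Riemannian curvature-dimension inequality, volume doubling property and the
Poincar\'e inequality}, Math. Ann. \textbf{358} (2014), 833--860.

\bibitem{BG}
F.~Baudoin and N.~Garofalo, \emph{Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with
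transverse symmetries}, J. Eur. Math. Soc. \textbf{19} (2017), 151--219.

\bibitem{BU}
A.~Bonfiglioli and F.~Uguzzoni, \emph{Representation formulas and Fatou--Kato theorems for heat operators on stratified groups},
Rend. Mat. Appl. (7) \textbf{25} (2005), 53--67.

\bibitem{CY}
H.-D. Cao and S.-T. Yau, \emph{Gradient estimates, Harnack inequalities and estimates for heat kernels of the sum of squares of
vector fields}, Math. Z. \textbf{211} (1992), 485--504.

\bibitem{DV}
M.~D. Donsker and S.~R.~S. Varadhan, \emph{Asymptotic evaluation of certain Markov process expectations for large time, I},
Comm. Pure Appl. Math. \textbf{28} (1975), 1--47.

\bibitem{DEM}
B.~K. Driver, N.~Eldredge, and T.~Melcher, \emph{Hypoelliptic heat kernels on infinite-dimensional Heisenberg groups},
Trans. Amer. Math. Soc. \textbf{368} (2016), 989--1022.

\bibitem{El}
N.~Eldredge, \emph{Precise estimates for the subelliptic heat kernel on H-type groups}, J. Math. Pures Appl. \textbf{92} (2009), 52--85.

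\bibitem{FS}
G.~B. Folland and E.~M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{GT}
E.~Grong and A.~Thalmaier, \emph{Curvature-dimension inequalities on sub-Riemannian manifolds obtained from Riemannian foliations:
part II}, Math. Z. \textbf{282} (2016), 131--164.

\bibitem{KPW}
P.~E. Kloeden, E.~Platen, and I.~W. Wright, \emph{The approximation of multiple stochastic integrals},
Stochastic Anal. Appl. \textbf{10} (1992), 431--441.

\bibitem{Levy}
P.~L\'evy, \emph{Wiener's random function, and other Laplacian random functions}, Proceedings of the Second Berkeley Symposium on
Mathematical Statistics and Probability, University of California Press, 1951, pp.~171--187.

\bibitem{Li}
H.-Q. Li, \emph{Estimation optimale du gradient du semi-groupe de la chaleur sur le groupe de Heisenberg},
J. Funct. Anal. \textbf{236} (2006), 369--394.

\bibitem{LY}
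P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{Qian}
B.~Qian, \emph{Positive curvature property for sub-Laplace on nilpotent Lie group of rank two},
Potential Anal. \textbf{39} (2013), 325--340.

\bibitem{VSC}
N.~Th. Varopoulos, L.~Saloff-Coste, and T.~Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

\bibitem{Wik}
M.~Wiktorsson, \emph{Joint characteristic function and simultaneous simulation of iterated It\^o integrals for multiple independent
Brownian motions}, Ann. Appl. Probab. \textbf{11} (2001), 470--487.

\end{thebibliography}

\end{document}
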